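# Kollár's rationalification problem: a proof for threefolds and counterexamples in every higher dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kollár asked whether every complex variety has a proper birational modification with rational singularities that is an isomorphism over the locus where the singularities are already rational. We show that the answer is yes in dimension at most three and no in every dimension at least four. In each dimension at least four we construct a quasi-projective variety with rational singularities that has no compactification with rational, or even Du Bois, singularities.

## 1. Introduction

Varieties are integral and separated over $\mathbb C$. A *modification* is a proper birational morphism of varieties. We write $X^{\rm rat}$ for the open set where $X$ has rational singularities.

**Problem (Kollár).** Does every variety $X$ have a modification $X'\to X$ that is an isomorphism over $X^{\rm rat}$, such that $X'$ has rational singularities?

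This is recorded as a conjecture by Berquist [Be] and as a question by DeVleming and Stapleton [DS].

**Previous results.** The answer is yes for surfaces, and when $X^{\rm rat}$ is smooth, by resolution of singularities. It is also yes when $X^{\rm rat}$ is klt, by [BCHM] (see Lemma 5.2). Berquist points out that the answer is unknown already for a threefold with a curve of singularities that are rational except at one point. DeVleming and Stapleton classify the models with rational singularities lying between a cone and its standard resolution. I know of no further general result.

Several analogous problems have positive answers. One can preserve:

- simple normal crossings (Szabó [Sz], Bierstone–Milman [BM]);
- semi-simple normal crossings of pairs (Bierstone–Vera Pacheco [BV]);
- normal crossings, if stacks are allowed [AT, BB, Wł];
- the Cohen–Macaulay locus (Česnavičius [Če]).

In particular, every Cohen–Macaulay variety has a Cohen–Macaulay compactification.

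**New results.** We settle the problem in all dimensions.

**Theorem A.** *For every $n\ge4$ there are a normal affine $n$-fold $X$, a smooth curve $C\subset X$ and a point $x\in C$ such that $X\setminus C$ is smooth, $X^{\rm rat}=X\setminus\{x\}$, and the following hold.*

1. *No modification of $X$ that is an isomorphism over a neighbourhood of the generic point of $C$ has rational singularities.*
2. *No modification of $X$ that is an isomorphism over $X^{\rm rat}$ is Du Bois.*
3. *Let $\overline X$ be any projective closure of $X$, and let $U=\overline X^{\rm rat}$. No proper variety containing $U$ as an open subset is Du Bois. In particular, $U$ has no compactification with rational singularities.*

**Theorem B.** *Every variety $X$ of dimension at most three has a projective modification $X'\to X$ that is an isomorphism over $X^{\rm rat}$, such that $X'$ has rational singularities. In particular, every quasi-projective threefold with rational singularities has a projective compactification with rational singularities.*

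**Method.** Our threefold construction resembles the *cleaning* idea of [BV, §7], which goes back to [BM]. A stratum that must be preserved cannot be blown up. At its bad limit points, one measures the failure by an obstruction that is monomial in the equations of a boundary divisor. One then lowers the exponents by blowing up the intersection of the stratum with the boundary. The Hilbert–Samuel function helps to recognise the good limit points [BV, §4].

For threefolds, we clean a curve $C$ at a point $t=0$ by one heavily weighted blow-up of $C\cap\{t=0\}$. A Hilbert function count identifies the new limit fibre. The main work is to choose weights for which this fibre is Du Bois. In higher dimensions, we exhibit an obstruction whose exponent in $t$ no modification can lower (Proposition 2.1).

Section 2 proves Theorem A. Sections 3–5 prove Theorem B and are independent of Section 2.

**Facts used.** We use coherent duality, resolution preserving the simple normal crossings (snc) locus, and the following.

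**(F1)** For a resolution $h:Z\to W$ one has $R^ih_*\omega_Z=0$ for $i>0$. The underlying variety of a klt pair has rational singularities. Finite quotients of rational singularities are rational, and Gorenstein rational singularities are canonical [KM, Chapters 2 and 5].

**(F2)** Rational singularities are Du Bois. If $W_1$, $W_2$ and their scheme-theoretic intersection are Du Bois, so is $W_1\cup W_2$ [Ko, Chapter 6].

**(F3)** Let $h:Z\to W$ be a resolution that is an isomorphism over $W\setminus\Sigma$, with $\Delta=h^{-1}(\Sigma)_{\rm red}$ an snc divisor. Then $Rh_*\mathcal O_Z(-\Delta)\to Rh_*\mathcal O_Z$ factors through the Du Bois complex $\underline\Omega^0_W$ [Ko, Chapter 6]. So if $W$ is Du Bois, the maps $R^ih_*\mathcal O_Z(-\Delta)\to R^ih_*\mathcal O_Z$ vanish for $i>0$.

**(F4)** If an effective Cartier divisor $H\subset W$ is Du Bois and $W\setminus H$ has rational singularities, then $W$ has rational singularities. This is [Pa, Corollary 1.12], extending [Sc, Theorem 5.1].

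## 2. The counterexamples

### 2.1. Construction

Fix $n\ge4$ and $N\ge2$. The line bundle $L=\mathcal O(2,3)$ on $\mathbb P^1\times\mathbb P^1$ has $h^0(L)=L^2=12$. Let $p_1,\dots,p_{12}$ be the base points of a general pencil in $|L|$. Let $p_1',\dots,p_{12}'$ be general points, so that no member of $|L|$ contains all of them. In an affine plane containing these 24 points, put
$$p_i(t)=p_i+t^N(p_i'-p_i).$$
Choose an open neighbourhood $T\subset\mathbb A^1$ of $0$ on which the $p_i(t)$ are distinct and, for $t\ne0$, lie on no common member of $|L|$.

Blow up these twelve sections in $\mathbb P^1\times\mathbb P^1\times T$, and take the product with $\mathbb P^{n-4}$. This gives a smooth projective family $V\to T$ of rational varieties of dimension $n-2$. Let $D$ be the pullback of $L$ minus the twelve exceptional divisors, and put $M=K_V-D$. Then:

**(a)** $H^i(V,\mathcal O_V)=0$ for $i>0$, and $H^0(V,K_V)=0$.

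**(b)** For $t\neq0$, all cohomology of $D|_{V_t}$ vanishes, because evaluation $H^0(L)\to\mathbb C^{12}$ is bijective. Hence $H^0(V,D)=0$. By Serre duality on the fibres, every $H^i(V,M)$ is killed by a power of $t$.

**(c)** The restriction of $\mathcal O(D)$ to $\{t^N=0\}$ is generated by two global sections $s^1,s^2$. Indeed, the family is trivial modulo $t^N$, and the pencil has no base points on $V_0$.

Choose a very ample divisor $A$ such that
$$H^i(V,lA)=H^i(V,lA+M)=0\qquad(i,l\ge1),$$
and such that $A-2M$ is very ample. Let $B=(b=0)$ be a general member of $|A-2M|$. It is smooth and irreducible. Define
$$p:\ Y=\operatorname{Spec}_V\bigoplus_{l\ge0}\bigl(\mathcal O(lA)\oplus\mathcal O(lA+M)\bigr)\longrightarrow V,$$
where the product $\mathcal O(M)\otimes\mathcal O(M)\to\mathcal O(A)$ is multiplication by $b$. For local generators $w$ of $\mathcal O(A)$ and $z$ of $\mathcal O(M)$, the equation of $Y$ is $z^2=bw$. So $Y$ has only transversal $A_1$ singularities. Let $E$ be the Cartier divisor $(w=0)$. Its complement $Y^\circ$ is smooth.

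Put $X=\operatorname{Spec}H^0(Y,\mathcal O_Y)$, a normal family of cones over $T$. Since $A$ is very ample, $Y\to X$ is projective and birational. It contracts $E$ to the curve of vertices $C\cong T$ and identifies $Y^\circ$ with $X\setminus C$. Let $x\in C$ be the point $t=0$.

For $i>0$ we have $H^i(Y,\mathcal O_Y)=H^i(V,M)$. By (b), $X\setminus\{x\}$ has rational singularities.

The variety $Y$ is a double cover of $\operatorname{Spec}_V\bigoplus_{l\geq0}\mathcal O(lA)$, so $\omega_Y\cong p^*\mathcal O(K_V+A-M)$. Since $\mathcal O_Y(-E)\cong p^*\mathcal O(A)$, we get
$$\omega_Y(E)\cong p^*\mathcal O(D),\qquad
p_*\omega_{Y^\circ}=\bigoplus_{l\in\mathbb Z}\bigl(\mathcal O(D+lA)\oplus\mathcal O(K_V+lA)\bigr).\tag{2.1}$$
The subsheaf $p_*\omega_Y$ is the part with $l\ge1$. By (a) and (b), the summands with $l\le0$ have no global sections. Therefore
$$H^0(Y^\circ,\omega_{Y^\circ})=H^0(Y,\omega_Y).\tag{2.2}$$

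### 2.2. An exponent that cannot be lowered

**Proposition 2.1.** *Let $X'\to X$ be a modification that is an isomorphism over a neighbourhood of the generic point of $C$. Let $C'\cong C$ be the strict transform of $C$, and $x'\in C'$ the point over $x$. For any resolution $h:Z\to X'$,*
$$t^{N-1}\cdot(R^{n-2}h_*\mathcal O_Z)_{x'}\neq0 .$$

*Proof.* After shrinking $T$ around $0$, the map $X'\to X$ is an isomorphism over a neighbourhood of $C\setminus\{x\}$. The sheaves $R^ih_*\mathcal O_Z$ do not depend on $Z$, so we may assume there is a projective birational morphism $q:Z\to Y$ over $X$. Put
$$Z^\circ=Z\setminus h^{-1}(C').$$
Then $Z^\circ$ contains $q^{-1}(Y^\circ)$, and the difference lies in $\{t=0\}$.

*Step 1: $t^{N-1}H^1(Z^\circ,\omega_Z)\ne0$.*

We view sheaves of forms as subsheaves of the sheaf of rational $n$-forms. Since $Y$ is canonical, $q^*\omega_Y\subset\omega_Z$. Together with (2.2), this gives:
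$$\text{a form that is regular on }q^{-1}(Y^\circ)\text{ is regular on all of }Z.\tag{2.3}$$
Let $\mathcal B=q^*(\omega_Y(E))$. On $q^{-1}(Y^\circ)$ we have $\mathcal B\subset\omega_Z$. Hence there is a least integer $j\ge0$ such that
$$t^j\mathcal B\subset\omega_Z\quad\text{on }Z^\circ .$$

Cover $V$ by affine open sets $V_\alpha$, with preimages $Z_\alpha$ in $Z^\circ$. Let $s$ be either of the sections in (c), and lift it to sections $s_\alpha\in H^0(V_\alpha,D)$. By (2.1), $s_\alpha$ is a section of $\mathcal B$ on $Z_\alpha$. As $s_\alpha-s_\beta\in t^N\mathcal B$, the forms $t^{j-N}(s_\alpha-s_\beta)$ define a Čech cocycle of $\omega_Z$ on $Z^\circ$.

Suppose that $t^{N-1}$ kills $H^1(Z^\circ,\omega_Z)$. Then there are regular forms $\eta_\alpha$ on $Z_\alpha$ with $t^{j-1}(s_\alpha-s_\beta)=\eta_\alpha-\eta_\beta$. So the rational form
$$\theta=t^{j-1}s_\alpha-\eta_\alpha$$
does not depend on $\alpha$.

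Assume $j\ge1$. Then $\theta$ is regular on $q^{-1}(Y^\circ)$, hence on $Z$ by (2.3). Thus $t^{j-1}s_\alpha$ is regular on $Z_\alpha$. This holds for both $s^1$ and $s^2$, whose lifts generate $\mathcal B$ along $t=0$. Elsewhere $t$ is a unit. So $t^{j-1}\mathcal B\subset\omega_Z$ on $Z^\circ$, contradicting the choice of $j$.

Assume $j=0$. Then $t\theta=s_\alpha-t\eta_\alpha$ is a regular form on $Y^\circ$. Its component in the summand $\mathcal O(D)$ of (2.1) is zero, because $H^0(V,D)=0$. Hence $s_\alpha\in t\,\mathcal O(D)$ for every $\alpha$. So both $s^1$ and $s^2$ vanish on $V_0$, contradicting (c).

*Step 2: duality.*

Put $\mathcal W=h_*\omega_Z=Rh_*\omega_Z$. Since $X$ is affine, (F1) gives $H^i(Z,\omega_Z)=0$ for $i>0$. Therefore
$$H^1(Z^\circ,\omega_Z)\cong H^2_{C'}(X',\mathcal W).$$
Let $\mathcal K$ be the cone of $\mathcal O_{X'}\to Rh_*\mathcal O_Z$, and let $\mathbb D=R\mathcal Hom(-,\omega^\bullet_{X'})$. Grothendieck duality gives a triangle
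$$\mathbb D\mathcal K\to\mathcal W[n]\to\omega^\bullet_{X'}\to .$$
The sections of the residual complex that are supported on the curve $C'$ lie in degrees $-1$ and $0$. So $H^i_{C'}(X',\omega^\bullet_{X'})=0$ for $i\le-2$. Since $n\ge4$, it follows that
$$H^2_{C'}(X',\mathcal W)\cong H^{2-n}_{C'}(X',\mathbb D\mathcal K).$$
The support of $\mathcal K$ meets $C'$ at most in $x'$, so the last group is $H^{2-n}_{x'}(\mathbb D\mathcal K)$. By local duality, this is the Matlis dual of $(R^{n-2}h_*\mathcal O_Z)_{x'}$. Step 1 completes the proof. ∎

### 2.3. Proof of Theorem A

Proposition 2.1 gives (1). Applied to $X'=X$, it also shows that $x\notin X^{\rm rat}$.

**(2)** Blowing up $\operatorname{Sing}Y\cong B$ gives a resolution $\widetilde Y\to X$. Its reduced exceptional divisor is snc. It consists of a copy of $V$ and a $\mathbb P^1$-bundle over $B$, meeting along a section of that bundle.

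Let $X'\to X$ be an isomorphism over $X\setminus\{x\}$. Choose a resolution $h:Z\to X'$ that dominates $\widetilde Y$, coincides with it over $t\neq0$, and makes
$$\Delta=h^{-1}(C'\cup\{t=0\})_{\rm red}$$
an snc divisor. Let $\Delta'$ be the union of the two components of $\Delta$ that dominate $T$. These components and their intersection are smooth modifications of $V$, of the $\mathbb P^1$-bundle, and of its section.

By (a), birational invariance and the Mayer–Vietoris sequence, $H^i(\Delta',\mathcal O)=0$ for $i>0$. Since $\Delta'$ maps to the affine curve $C'$, we get $R^ih_*\mathcal O_{\Delta'}=0$ for $i>0$. Hence $R^{n-2}h_*\mathcal O_Z(-\Delta')\to R^{n-2}h_*\mathcal O_Z$ is surjective.

Now $t\,\mathcal O_Z(-\Delta')\subset\mathcal O_Z(-\Delta)$. So the image of
$$\gamma:R^{n-2}h_*\mathcal O_Z(-\Delta)\to R^{n-2}h_*\mathcal O_Z$$
contains $t\cdot R^{n-2}h_*\mathcal O_Z$. As $N\ge2$, Proposition 2.1 shows that $\gamma\neq0$ at $x'$. By (F3), $X'$ is not Du Bois.

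**(3)** Let $W$ be a proper variety containing $U$, and let $\Gamma\subset W\times\overline X$ be the closure of the diagonal of $U$. Both projections from $\Gamma$ are isomorphisms over $U$. Let $X'$ be the part of $\Gamma$ over $X$, and take $Z,\Delta,\gamma$ as in (2). Extend $Z$ to a resolution $\overline Z\to\Gamma$ in which the complement $\overline\Delta$ of $Z\setminus\Delta$ is an snc divisor. Then (F3) applies to $f:\overline Z\to W$ and $\overline\Delta$.

Let $y\in W$ be the image of $x'$. The fibre of $\Gamma\to W$ over $y$ lies in $\{y\}\times(\overline X\setminus U)$, and $x$ is isolated in $\overline X\setminus U$. So $h^{-1}(x')$ is open and closed in $f^{-1}(y)$. By the theorem on formal functions, the completion of $\gamma$ at $x'$ is a direct summand of the completion at $y$ of
$$R^{n-2}f_*\mathcal O_{\overline Z}(-\overline\Delta)\to R^{n-2}f_*\mathcal O_{\overline Z}.$$
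This map is therefore nonzero, and $W$ is not Du Bois. ∎

## 3. Trees of cones

We now turn to Theorem B. This section describes the surfaces that will appear as limit fibres.

Let $K$ be a field of characteristic zero. A *piece* is a $\mathbb Q$-divisor $Q=\sum a_jq_j$ on $\mathbb P^1_K$, where the $q_j$ are at least three distinct marked $K$-points. Each marked point is labelled *free* or *glued*, and we require $a_j\notin\mathbb Z$ at the free points. The piece is *good* if
$$\delta(n):=\sum_{q_j\text{ free}}\lfloor na_j\rfloor+\sum_{q_j\text{ glued}}(\lceil na_j\rceil-1)\ \ge\ -1\qquad\text{for all }n\ge1 .$$
A good piece has $\deg Q>0$. Indeed, if $m\ge2$ is a common denominator of the $a_j$, then
$$-2\le\delta(1)+\delta(m-1)\le m\deg Q-3 .$$

The *cone* of the piece is $S=\bigoplus_{n\ge0}H^0(\mathbb P^1,\lfloor nQ\rfloor)$. The *ray* at a glued point $q_j$ is the ring
$$\bigoplus_{n\ge0,\ na_j\in\mathbb Z}\mathcal O(\lfloor nQ\rfloor)|_{q_j}\cong K[u].$$
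Evaluation, taken to be zero in the other degrees, is a ring map from $S$ to the ray. The subsheaf of $\mathcal O(\lfloor nQ\rfloor)$ killed by all these evaluations has degree $\delta(n)$. So for a good piece and $n\geq1$:
$$H^1(\lfloor nQ\rfloor)=0,\text{ and }S_n\text{ surjects onto the direct sum of the rays in degree }n.\tag{3.1}$$

A *tree of cones* is a finite tree together with the following data:

- a good piece at each vertex $v$, with the grading of its cone $S_v$ rescaled by a positive rational number;
- an assignment of distinct glued points of that piece to the edges at $v$;
- for each edge, a graded isomorphism between its two rays.

Its *ring* $G\subset\prod S_v$ consists of the tuples that agree on the identified rays. The same matching conditions define, in each degree $\rho\ge0$, a sheaf on the corresponding nodal tree of projective lines. We call it the *degree $\rho$ sheaf*. It has $H^0=G_\rho$ and $H^1=0$: for $\rho>0$ this follows from (3.1), and for $\rho=0$ it is the structure sheaf. Also by (3.1), in positive degrees $G$ surjects onto the direct sum of the rays not used by edges.

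**Lemma 3.1.** *If $K=\mathbb C$, then $\operatorname{Spec}G$ is Du Bois. Away from its vertex it has only smooth points and double normal crossings.*

*Proof.* Each $\operatorname{Spec}S_v$ is a normal surface, smooth away from its vertex. Its geometric genus is $\sum_{n\ge0}h^1(\lfloor nQ_v\rfloor)$ by [Pi]. This is zero, so the singularity is rational. Distinct rays give lines that meet only at the vertex.

Removing a leaf $v$ of the tree writes $G=G'\times_{\mathbb C[u]}S_v$, with both maps surjective. So $\operatorname{Spec}G'$ and $\operatorname{Spec}S_v$ meet scheme-theoretically in a smooth line. Both assertions follow by induction, using (F2). ∎

Next we prove the numerical lemma that produces good pieces. Let $f:\mathbb Z_{>0}\to\mathbb Z$ be superadditive, meaning $f(m+n)\ge f(m)+f(n)$. All such functions below have finite *slope*
$$\sigma(f)=\lim f(n)/n=\sup f(n)/n .$$
Call $f$ *deficient* if $f(n)+1\le\sigma(f)n$ for some $n$. In that case $(f(n)+1)/n$ attains its minimum.

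Adding a superadditive function preserves deficiency. The function $\lceil na\rceil-1$ is deficient for $a\in\mathbb Q$. The function $\lfloor na\rfloor+\lfloor nb\rfloor$ is deficient for $a,b\in\mathbb Q\setminus\mathbb Z$: one of $n=1$ and $n=m-1$ works, where $m$ is a common denominator.

**Lemma 3.2.** *Let $f,g$ be superadditive and deficient.*

1. *If $f+g\ge-1$, there is $\alpha\in\mathbb Q$ with $f(n)+\lceil n\alpha\rceil\ge0$ and $g(n)+\lceil-n\alpha\rceil\ge0$ for all $n$.*
2. *Suppose that $f,g\ge0$, and that no $n,m\ge1$ satisfy both $f(n)<m$ and $g(m)<n$. Then there is a rational $\alpha>0$ with $f(n)\ge\lfloor n\alpha\rfloor$ and $g(n)\ge\lfloor n/\alpha\rfloor$ for all $n$.*

*Proof.* (1) We claim that, for all $n,m$,
$$\frac{-1-f(n)}n<\frac{1+g(m)}m .$$
This holds for $n=m$. If it fails for $(n,m)$ with $n>m$, then it fails for $(n-m,m)$, because
$$-1-f(n-m)\ge-1-f(n)+f(m)\ge(-1-f(n))-(1+g(m)).$$
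The case $m>n$ is symmetric, so the Euclidean algorithm proves the claim. By deficiency, the left side attains its maximum and the right side its minimum. Take $\alpha$ strictly between them.

(2) The subsets $\mathcal A=\{(n,m):m>f(n)\}$ and $\mathcal B=\{(n,m):n>g(m)\}$ of $\mathbb Z_{>0}^2$ are disjoint. We claim that $a_2/a_1>b_2/b_1$ for all $a\in\mathcal A$ and $b\in\mathcal B$.

Take a counterexample with the least sum of coordinates. If $a_1\ge b_1$ and $a_2\le b_2$, then $(a_1,b_2)\in\mathcal A\cap\mathcal B$, which is impossible. So the inequality $a_2/a_1\le b_2/b_1$ forces either $b-a$ or $a-b$ to have both coordinates positive. In the first case, $a\notin\mathcal B$ gives
$$g(b_2-a_2)\le g(b_2)-g(a_2)<b_1-a_1,$$
so $(a,b-a)$ is a smaller counterexample. In the second case, $(a-b,b)$ is a smaller counterexample in the same way.

This proves the claim. Take $\alpha$ strictly between $\max_m m/(g(m)+1)$ and $\min_n(f(n)+1)/n$. ∎

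## 4. Degenerating a rational surface singularity

Call a vertex of a tree a *fork* if its valency is at least three.

**Proposition 4.1.** *Let $(R,\mathfrak m,K)$ be the local ring of a threefold at the generic point of a curve, and suppose that it is a rational singularity. Assume that the exceptional curves of its minimal resolution are copies of $\mathbb P^1_K$ meeting in $K$-points, and that their dual tree $\Gamma$ has a fork.*

*Then $R$ has a multiplicative filtration $(I_\rho)_{\rho\ge0}$ such that:*

- *its jumps lie in a discrete subgroup of $\mathbb Q$, and $I_{>0}=\mathfrak m$;*
- *it is cofinal with the $\mathfrak m$-adic filtration and invariant under automorphisms of $R$;*
- *its graded ring is the ring of a tree of cones over $K$.*

The proof straightens Laufer's computation sequence into a ray. Cutting a rational graph along an edge with a rational slope also appears in Némethi's work on L-spaces [Né].

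*Proof.* Write $E_v^2=-b_v\le-2$. The *core* is the subtree spanned by the forks. The rest of $\Gamma$ consists of chains attached to forks, called *tails*. Root $\Gamma$ at a fork $r$ that carries at least two tails.

*Step 1: a path of cycles.*

Start with one curve, and repeatedly add to the current cycle $Z$ a curve with $Z\cdot E_v>0$. This ends at the fundamental cycle $Z_0$, which satisfies $Z_0\cdot E_v\le0$ for all $v$. Rationality forces $Z\cdot E_v=1$ at each step [La]. We may arrange that the sequence passes through $\sum E_v$.

Concatenate the translates of this sequence by multiples of $Z_0$. We get an infinite path of cycles starting from $\sum E_v$. Each step adds a curve $E_v$ with $Z\cdot E_v\le1$, and every coefficient $Z_v$ tends to infinity.

Define functions on $\mathbb Z_{>0}$, recursively from the leaves, by
$$g_v(n)=b_vn-\sum_{u\text{ child of }v}\nu_u(n),\qquad
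\nu_u(n)=\min\{m\ge1:\ g_u(m')\ge n\text{ for all }m'\ge m\}.$$
We claim that at the step raising $Z_v$ from $n$ to $n+1$,
$$Z_u\ge\nu_u(n)\text{ for every child }u,\qquad g_v(n)\ge Z_{\text{parent}(v)}-1,$$
where the parent coefficient is $0$ for the root.

We use induction from the leaves. For each $m'\ge Z_u$, the coefficient of $E_u$ is raised from $m'$ at a later step, when $Z_v\ge n+1$. So $g_u(m')\ge n$ by induction, which is the first inequality. The second then follows from $Z\cdot E_v\le1$.

In particular, each $\nu_u(n)$ is finite, and
$$g_r\ge-1,\qquad g_u\ge0\quad(u\ne r).$$

By induction, $g_v$ is superadditive and $\nu_u$ is subadditive. For $u\ne r$ we have $\sigma(g_u)>0$, and $-\nu_u$ has slope $-1/\sigma(g_u)$.

Along a tail, $\sigma(g_u)=b_u-1/\sigma(g_{u'})$, where $u'$ is the child of $u$ and the last term is omitted at the leaf. These numbers are rational and greater than $1$. If $u$ is the first vertex of a tail, put $\alpha_u=1/\sigma(g_u)\in(0,1)$. Then $\nu_u(n)\ge\lceil n\alpha_u\rceil$. In particular, $-\nu_{u_1}-\nu_{u_2}$ is deficient for any two tails.

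If $g_u$ is deficient, so is $-\nu_u$. Indeed, if $n=g_u(m)+1\le\sigma(g_u)m$, then $\nu_u(n)\ge m+1\ge n/\sigma(g_u)+1$. A core vertex with no child in the core carries at least two tails. By induction, $g_v$ is deficient for every core vertex $v$.

*Step 2: straightening.*

We construct positive rational numbers $e_v$ on the core such that, for every core vertex $v$ and every $n\ge1$,
$$b_vn-\sum_{\text{tails }u\text{ at }v}\lceil n\alpha_u\rceil-\sum_{\text{core neighbours }u}\bigl(\lfloor ne_u/e_v\rfloor+1\bigr)\ge-1.\tag{4.1}$$

Work outwards from the root, keeping at each vertex reached a function $\varphi_v\ge-1$. Start with $\varphi_r=g_r$ and $e_r=1$. Let $u$ be an untreated core child of $v$, so that $\varphi_v$ contains the summand $-\nu_u$. Put $f=\varphi_v+\nu_u$.

The function $f$ is superadditive. It is deficient, because it contains either two tail terms or a term $-(\lfloor n\beta\rfloor+1)$, with $\beta$ rational, coming from the parent of $v$. Moreover $f\ge\nu_u-1\ge0$. So $f(n)<m$ implies $m\ge\nu_u(n)$, and hence $g_u(m)\ge n$.

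Let $\alpha$ be given by Lemma 3.2(2) for $f$ and $g_u$. Set
$$e_u=\alpha e_v,\qquad\varphi_v(n)=f(n)-(\lfloor n\alpha\rfloor+1),\qquad\varphi_u(n)=g_u(n)-(\lfloor n/\alpha\rfloor+1).$$
Both functions are at least $-1$. When all core edges have been treated, the inequalities $\nu_u(n)\ge\lceil n\alpha_u\rceil$ for the tails give (4.1).

The coordinatewise minimum of two solutions of (4.1) is a solution. Taking the minimum over an orbit, we may assume that $(e_v)$ is invariant under all automorphisms of the weighted tree $\Gamma$.

Now keep the values at the forks. Define, or redefine, the other $e_u$ so that $E=\sum e_vE_v$ satisfies $E\cdot E_u=0$ at every non-fork $u$. These values are positive. At the first vertex $u$ of a tail at $v$, we get $e_u/e_v=\alpha_u$. On a chain joining two forks, the old values satisfied $E\cdot E_u\le0$, by (4.1) with $n\to\infty$. By negative definiteness, the new values there are no larger. So (4.1) still holds at every fork.

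*Step 3: the graded ring.*

Put
$$I_\rho=H^0(\mathcal O(-\lceil\rho E\rceil)),\qquad E_\rho=\sum_{\rho e_v\in\mathbb Z}E_v,\qquad\mathcal L_\rho=\mathcal O(-\lceil\rho E\rceil)|_{E_\rho}.$$
The $\mathcal L_\rho$ are the successive quotients of the sheaves $\mathcal O(-\lceil\rho E\rceil)$.

On a fork $E_v$, mark the intersection points with the other curves. Label the points on tails free and the others glued. Represent $-(E/e_v)|_{E_v}$ by a divisor $Q_v$ supported on the marked points, with coefficient congruent to $-e_u/e_v$ modulo $\mathbb Z$ at $E_u\cap E_v$. Then (4.1) says exactly that $Q_v$ is good. If $n=\rho e_v$ is an integer, then $\mathcal L_\rho|_{E_v}\cong\mathcal O(\lfloor nQ_v\rfloor)$, compatibly with products.

Let $u$ be a non-fork with $\rho e_u\in\mathbb Z$. The numbers $\rho e_{u'}$ at its one or two neighbours have the integer sum $b_u\rho e_u$. There are two cases.

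- They are integers. Then the whole chain of non-forks through $u$ lies in $E_\rho$, together with its adjacent forks, and $\mathcal L_\rho$ is trivial on that chain.
- They are two non-integers. Then $E_u$ is a connected component of $E_\rho$ on which $\mathcal L_\rho$ has degree $-1$.

The trivial bundles on a chain joining two forks identify the rays at its ends. For adjacent forks, the rays are identified at the intersection point. This defines a tree of cones whose vertices are the forks, and $\mathcal L_\rho$ has the same cohomology as its degree $\rho$ sheaf.

Thus $H^1(\mathcal L_\rho)=0$ for all $\rho\ge0$. By the theorem on formal functions, $H^1(\mathcal O(-\lceil\rho E\rceil))=0$ for all $\rho\geq 0$. Hence $I_\rho/I_{>\rho}=H^0(\mathcal L_\rho)$, which identifies the graded ring. The other properties hold because the $e_v$ are positive, rational and invariant. ∎

When the curve specialises to a closed point, marked points may collide, and there may be monodromy. The next result deals with both.

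**Proposition 4.2.** *Let $O$ be the local ring of a smooth curve at a closed point, with uniformiser $t$ and fraction field $K$. Let $G$ be the ring of a tree of cones over $K$. Suppose that $\mu_e$ acts on $O$, with $t\mapsto\zeta t$, and semilinearly on $G$, permuting the graded cones and their labelled marked points.*

*After adjoining a root of $t$ and enlarging $\mu_e$ accordingly, there is an invariant, finitely generated, graded $O$-subalgebra $\mathcal G\subset G$ with $\mathcal G_0=O$ and $\mathcal G[1/t]=G$, such that $\mathcal G/t\mathcal G$ is the ring of a tree of cones over $\mathbb C$.*

*Proof.* For each piece $Q_v=\sum a_jq_j$, let $\mathcal P_v\to\operatorname{Spec}O$ be the stable model of the marked line, with sections $\bar q_j$. Its special fibre is a tree of lines $P_i$. At a node $q_{ii'}=P_i\cap P_{i'}$, it has formal equation $\xi\eta=t^{\ell_{ii'}}$.

Write homogeneous elements of $S_v$ as $\phi z^n$, with $\phi\in K(\mathbb P^1)$. A *system* is a choice of a rational number $c_i$ for each component $P_i$ of each special fibre. It defines valuations and pieces
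$$w_i(\phi z^n)=\operatorname{ord}_{P_i}\phi+nc_i,\qquad
Q_i=\sum_j a_j\,\bar q_j|_{P_i}+\sum_{i'}\frac{c_{i'}-c_i}{\ell_{ii'}}\,q_{ii'},$$
where the nodes are labelled glued.

Suppose that a glued section $\bar q_j$ meets $P_i$ and has local equation $y$. Then $w_i$ induces a valuation on the ray at $q_j$, namely $\operatorname{ord}_t\bigl((\phi y^{na_j})(q_j)\bigr)+nc_i$. Call the system *admissible* if every $Q_i$ is good and the induced valuations agree on identified rays.

*Existence.* Fix $v$, and cut the special fibre of $\mathcal P_v$ at one node at a time. Each cut splits a function $\delta\ge-1$ as $f+g$. By stability, each side carries at least two marked points, counting earlier cuts. So $f$ and $g$ are deficient.

Lemma 3.2(1) gives coefficients $\alpha$ and $-\alpha$ at the two new glued points for which both sides again satisfy $\delta\ge-1$. Since the fibre is a tree, these coefficients are realised by numbers $c_i$, unique up to a common constant. Since the vertices $v$ also form a tree, we can choose these constants so that the valuations on the rays agree.

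*Invariance.* Changing $z$ by a function whose divisor is supported on the marked points changes each $Q_i$ by a principal divisor supported on its marked points. So admissibility depends only on the valuations $w_i$. Stable models are canonical, so $\mu_e$ permutes the admissible systems.

The coordinatewise maximum of two admissible systems $c,c'$ is admissible. Indeed, if $c_i\ge c_i'$, passing from $c$ to the maximum can only increase the coefficients of $Q_i$. The conditions on rays are also preserved. The maximum over an orbit is therefore an invariant admissible system.

Adjoining a root of $t$ multiplies all $c_i$ and $\ell_{ii'}$ by its degree. So we may assume that the $c_i$ are integers.

*Reduction.* Put
$$\mathcal Q_v=\sum a_j\bar q_j+\sum c_iP_i,\qquad\mathcal F_n=\mathcal O_{\mathcal P_v}(\lfloor n\mathcal Q_v\rfloor),\qquad\mathcal S_v=\bigoplus_{n\ge0} H^0(\mathcal F_n)z^n .$$
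The divisor $\mathcal Q_v$ is $\mathbb Q$-Cartier, and its degree on $P_i$ is $\deg Q_i>0$. So $\mathcal S_v$ is finitely generated.

Consider a node $\xi\eta=t^\ell$, with $\xi$ a coordinate on $P_i$, and put $\alpha=(c_{i'}-c_i)/\ell$. The completion of $\mathcal F_n$ there is spanned by the monomials $\xi^at^b$ with
$$b\ge-nc_i,\qquad b\ge-nc_{i'}-a\ell .$$
Modulo $t$, one monomial survives for each $a\in\mathbb Z$. It restricts to $\xi^a$ on $P_i$ if $a\ge-n\alpha$, and to $\eta^{-a}$ on $P_{i'}$ if $a\le-n\alpha$. Its other restrictions are zero.

Hence $\mathcal F_n/t\mathcal F_n$ is the degree $n$ sheaf of a tree of cones with pieces $Q_i$. Its $H^1$ vanishes, so $\mathcal S_v/t\mathcal S_v$ is the ring of that tree. By Nakayama's lemma, in positive degrees $\mathcal S_v$ surjects onto the direct sum of the integral rays $O[u]$ at its glued points.

Let $\mathcal G\subset\prod\mathcal S_v$ consist of the tuples that agree on identified rays. It is invariant, being defined by the conditions $w_i\ge0$. It is finitely generated, being an iterated fibre product along surjections. In each degree it is the kernel of a surjection of finite free $O$-modules, so its formation commutes with reduction modulo $t$. Thus $\mathcal G/t\mathcal G$ is the ring of the tree formed by all the pieces $Q_i$. ∎

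## 5. Cleaning, and the proof of Theorem B

In this section, calling a variety *klt* includes the requirement that its canonical divisor be $\mathbb Q$-Cartier.

**Proposition 5.1.** *Let $X$ be a normal threefold and $C\subset X$ a curve that is smooth at $x$. Suppose that $X$ is rational but not klt at the generic point of $C$. Then there is an ideal cosupported at $x$ whose blow-up $X'$ has the following property. Let $C'$ be the strict transform of $C$, and $x'\in C'$ the point over $x$. Some neighbourhood of $x'$ has rational singularities and is klt outside $C'$.*

*Proof.* The geometric resolution graph at the generic point of $C$ has a fork, since a chain gives a cyclic quotient singularity.

*Step 1: preparation.*

We may replace $(X,x)$ by an affine étale neighbourhood. This affects neither the ideals cosupported at $x$ nor the conclusion. Choose a function $t$ that restricts to a uniformiser of $C$ at $x$ and has no other zero on $C$.

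Every finite cover of $C$ is, étale locally over $x$, given by roots of $t$. So after passing to a further étale neighbourhood and adjoining $t^{1/e}$, we can apply Proposition 4.1 at the generic point of $C$. After enlarging $e$, we can apply Proposition 4.2. The filtration of Proposition 4.1 commutes with this enlargement, which is étale at that generic point.

Let $\operatorname{Spec}A\to X$ be the resulting $\mu_e$-cover. Rename $t^{1/e}$ as $t$, and keep the names $C$ and $x$ for their reduced preimages. Let $P\subset A$ be the ideal of $C$, and put $R=A_P$ and $O=\mathcal O_{C,x}$. After rescaling degrees, we have an invariant filtration $(I_d)_{d\in\mathbb N}$ of $R$ and an invariant model $\mathcal G\subset G=\operatorname{gr}R$.

Choose homogeneous generators $g_i$ of $\mathcal G$, of degrees $d_i\ge1$, that are eigenvectors for $\mu_e$. Multiply each $g_i$ by $t^{cd_i}$, for one large $c$, and by a suitable invariant unit of $O$. This replaces $\mathcal G$ by an isomorphic invariant model, and makes $g_i$ the initial form of an eigenvector $f_i\in A\cap I_{d_i}$. By adding redundant generators, we may also assume that $t^aP\subset(f_i)_i$ for some $a$.

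*Step 2: the cleaning blow-up.*

For an integer $\lambda>a$, put
$$y_i=f_i/t^{\lambda d_i},\qquad A_\lambda=A[y_i]_i\subset A[1/t].$$
Then
$$PA_\lambda\subset t^{\lambda-a}(y_i)_i\,A_\lambda.\tag{5.1}$$
Let $m=\lambda\max d_i$. By (5.1), $\operatorname{Spec}A_\lambda$ is the $t^m$-chart of the blow-up of
$$\mathfrak b=(t^m)+(t^my_i)_i+P^m\subset A.$$
This ideal is invariant and cosupported at $x$. The strict transform of $C$ meets $t=0$ at the point $t=y_i=0$.

*Step 3: for $\lambda\gg0$, the assignment $g_i\mapsto y_i$ gives an isomorphism $\mathcal G/t\mathcal G\cong A_\lambda/tA_\lambda$.*

By (5.1), the $y_i$ generate $A_\lambda/tA_\lambda$ over $\mathbb C$, and for this step we may localise $A$ at $x$. We first show:
$$\text{for }h\in A\cap I_d\text{ there is }c,\text{ independent of }\lambda,\text{ with }t^ch\in t^{\lambda d}A_\lambda.\tag{5.2}$$
Since $G=\mathcal G[1/t]$, we can repeatedly multiply by a power of $t$ and cancel the initial form by a polynomial in the $f_i$. By cofinality, finitely many steps give
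$$t^{c_1}h=\Psi(f)+h',\qquad h'\in A\cap P^dR,$$
where every monomial of $\Psi\in A[Y_i]_i$ has weighted degree at least $d$. The module $(A\cap P^dR)/P^d$ has finite length, so $t^{c_2}h'\in P^d$ for some $c_2$. Now (5.2) follows from (5.1).

Let $\Phi$ be a homogeneous relation of degree $d$ among the $g_i$, and lift its coefficients from $O$ to $A$. Then $\Phi(f)\in A\cap I_{d+1}$. By (5.2),
$$\Phi(y)=t^{-\lambda d}\Phi(f)\in t^{\lambda-c}A_\lambda .$$
Finitely many such $\Phi$ generate all relations. So for large $\lambda$ we obtain a surjection $\mathcal G/t\mathcal G\to A_\lambda/tA_\lambda$.

To prove injectivity, we compare Hilbert functions. Let $J_n\subset A_\lambda$ be generated by the monomials in the $y_i$ of weighted degree at least $n$. By (5.1), $A_\lambda/J_n$ is a finite $A$-module killed by a power of $P$. Its localisation at $P$ surjects onto $R/I_n$. For a finite module supported on $C$, the length modulo $t$ is at least the generic length. Therefore
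$$\dim_{\mathbb C}A_\lambda/(t,J_n)\ \ge\ \operatorname{length}R/I_n=\sum_{d<n}\dim_KG_d=\dim_{\mathbb C}(\mathcal G/t\mathcal G)_{<n}.$$
So the surjection is injective on $(\mathcal G/t\mathcal G)_{<n}$ for every $n$. This proves Step 3.

*Step 4: the singularities.*

Choose $h\in A\setminus P$ that vanishes on all components of $\operatorname{Sing}(\operatorname{Spec}A)$ other than $C$. Near $x$, write $h=t^cu+h'$, with $u$ a unit and $h'\in P$. By (5.1), for large $\lambda$ the function $h/t^c$ is a unit along $t=0$ in $\operatorname{Spec}A_\lambda$.

So in a neighbourhood of the point $t=y_i=0$, the locus $t\ne0$ is smooth outside $C$ and rational along $C$. The divisor $t=0$ is Du Bois, by Step 3 and Lemma 3.1. By (F4), this neighbourhood has rational singularities. By Lemma 3.1, it is Gorenstein outside the strict transform of $C$, and so it is canonical there.

Let $X'=(\operatorname{Bl}_{\mathfrak b}\operatorname{Spec}A)/\mu_e$. This is the blow-up of $(\mathfrak b^k)^{\mu_e}$ for sufficiently divisible $k$, an ideal cosupported at $x$. By (F1), $X'$ is rational near $x'$.

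At the nearby codimension two points outside $C'$, it is a finite quotient of a smooth or Du Val surface singularity, and hence klt. The non-klt locus is closed. Near $x'$ it therefore consists of $C'$ and finitely many other points, which we remove by shrinking the neighbourhood. ∎

The remaining singularities are removed by a standard application of the minimal model program.

**Lemma 5.2.** *Let $X$ be a normal variety that is klt outside a closed set $\Sigma$. There is a modification $X^+\to X$, an isomorphism over $X\setminus\Sigma$, such that $X^+$ has rational singularities. It carries a relatively ample line bundle that is trivial over $X\setminus\Sigma$.*

*Proof.* Choose $m$ such that $mK_X$ is Cartier outside $\Sigma$. Let $X_1$ be the normalised blow-up of the first Fitting ideal of $\mathcal O(mK_X)$, which is cosupported in $\Sigma$. The line bundle $\mathcal O(mK_X)|_{X\setminus\Sigma}$ extends to a line bundle $\mathcal N$ on $X_1$.

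Take a projective log resolution $Z\to X_1$ with reduced exceptional divisor $\Delta$. For small rational $\epsilon>0$, let $(X^+,(1-\epsilon)\Delta^+)$ be the log canonical model of the klt pair $(Z,(1-\epsilon)\Delta)$ over $X_1$. It exists over affine open sets by [BCHM, Theorem 1.2], and these models glue by uniqueness. It is a klt pair, so $X^+$ has rational singularities.

Over $X\setminus\Sigma$, the divisor $K_Z+(1-\epsilon)\Delta$ is the pullback of $K_X$ plus an effective exceptional divisor. So $X^+\to X$ is an isomorphism there.

For sufficiently divisible $k$, twist $km(K_{X^+}+(1-\epsilon)\Delta^+)$ by the pullback of $\mathcal N^{-k}$. The result is ample over $X_1$ and trivial over $X\setminus\Sigma$. Twisting further by a large power of $\mathcal O_{X_1}(1)$ gives the required bundle. ∎

**Proof of Theorem B.** Put $U=X^{\rm rat}$. Every modification below is projective and is an isomorphism over $U$, and we keep the name $X$ for its source.

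Normalise $X$. Let $S$ be the non-klt locus of $U$, and $\overline S$ its closure in $X$. Then $\dim S\le1$, so $\overline S\setminus U$ is finite. After blowing up points outside $U$ and normalising, we may assume that $\overline S$ is a smooth curve near each point of $\overline S\setminus U$.

Apply Proposition 5.1 at each of these points, and normalise. Now $X$ has rational singularities in a neighbourhood of the new closure $\overline S$, and that neighbourhood can be chosen to be klt outside $\overline S$. Consequently the non-klt locus $\Sigma$ of $X\setminus\overline S$ is closed in $X$. It is also disjoint from $U$.

Apply Lemma 5.2 to $X\setminus\overline S$, and glue the result to the identity of $X\setminus\Sigma$. The relatively ample bundle glues to the trivial bundle, so the resulting modification is projective. It is an isomorphism over $U$, and its source has rational singularities.

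For the last assertion of the theorem, apply this to any projective closure. ∎
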